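\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\def\proof{\noindent{\bf Proof:}\hskip10pt}
\def\QED{\hfill $\Box$ \vskip 2mm}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\e{{\rm e}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}
\centerline{\LARGE \bf The order of magnitude of the maximum}
\vskip 2mm
\centerline{\LARGE \bf agreement subtree of two random trees}
\vskip 12mm

\noindent{\bf Summary. }{\small Let $M_n$ be the size of the largest set of labels on which two independent random binary trees with $n$ labeled leaves induce the same subtree. We prove, for uniform trees (rooted or not) and for Yule--Harding trees, that there is an exponent $\beta$ such that $M_n$ is of order exactly $n^{\beta}$, in probability and for all positive moments. In particular there is no logarithmic correction. For Yule--Harding trees we also show that $0.467<\beta<0.494$. The proof treats the labels as balls thrown into the boxes of a product of two random cascades.}
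\vskip 5mm
\noindent{\bf A.M.S. Classification.} 60 C 05, 60 J 80, 92 D 15.
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

The maximum agreement subtree is a classical measure of the similarity between two evolutionary trees on the same set of species. It goes back to Finden and Gordon \cite{FG}, and can be computed by dynamic programming \cite{SW}. To decide whether an observed agreement is significant, one needs to know how large it would be for two unrelated trees. We refer to the book by Semple and Steel \cite{SS} for background.

We identify a rooted binary tree whose leaves are labeled by a finite set $X$ with the family of its {\it clusters}, that is, of the sets of leaves that descend from its vertices. The tree induced on a subset $S\subseteq X$ has for clusters the non-empty traces on $S$ of those of the original tree. Given two independent random trees on $\{1,\ldots,n\}$, we write $M_n$ for the largest size of a subset on which they induce the same tree. There are two standard models. In the first, the trees are {\it uniform}. In the second, they have the {\it Yule--Harding} law: the labels are split into two clusters, the first of which is a uniform subset whose size is uniform on $\{1,\ldots,n-1\}$, and each cluster is then split in the same way. The uniform model is also often studied for unrooted trees.

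The problem of finding the order of magnitude of $M_n$ was raised by Bryant, McKenzie and Steel \cite{BMS}, who proved the upper bound $O(\sqrt n)$ in the uniform case. Bernstein {\it et al.} \cite{Bern} extended this bound to Yule--Harding trees, and gave lower bounds of order $n^{1/8}$ and $n^{0.344}$ for the mean in the two models. For uniform trees, the exponent in the lower bound was raised to $0.366$ by Aldous \cite{Ald22} and to $0.4464$ by Khezeli \cite{Khe}. Budzinski and S\'enizergues \cite{BS} then showed that the exponent in the upper bound can be taken strictly less than $1/2$. Sharp results are available for some neighboring questions: randomly labeled trees with the same shape \cite{MS}, common subtrees of unlabeled Bienaym\'e trees \cite{Angel}, and increasing subsequences in Brownian separable permutons \cite{ABBDS}. But to the best of our knowledge, even the convergence of $\ln \E(M_n)/\ln n$ has remained open in both models.

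We shall prove that in each model there are an exponent $\beta$ and constants $0<c<C<\infty$ such that
$$c\,n^{\beta}\leq \E(M_n)\leq C\,n^{\beta}\qquad\hbox{for all }n\geq 1\,,$$
and that $M_n/n^{\beta}$ and its inverse are tight. The exponent is the same for rooted and unrooted uniform trees. For Yule--Harding trees, we shall further see that $0.467<\beta<0.494$, which rules out the order $\sqrt n$. We do not find the value of $\beta$, and we do not prove that $M_n/n^{\beta}$ converges.

Our starting point is the work of Bertoin \cite{Ber} on balls thrown into the nested boxes of a multiplicative cascade. There the two sources of randomness are handled separately. Poissonization gives estimates for the balls that are uniform in the masses of the boxes. Large deviations for the cascade, which rest on the sums of powers of these masses, then describe the boxes with mass of order $1/n$, and these boxes account for the asymptotics. Here a label is a ball thrown into a product of two cascades. The new difficulty is that the relevant boxes are selected by an optimization, so they need not look like typical ones. We show that the boxes which carry an optimal tree can be described with a bounded number of bits per box, at every scale. A union bound, in the spirit of those used for greedy lattice animals \cite{CGGK}, then shows that most of them have the expected mass and remain usable when the number of balls is changed. It follows that $\E(M_n)$ is multiplicative up to constants.

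Section 2 introduces the occupancy scheme and gathers the estimates that we need. The main results are stated and proved in Section 3, which ends with the bounds for Yule--Harding trees. The proof of the main technical statement occupies the Appendix. Throughout, $c$ and $C$ denote positive finite constants whose values may change from line to line.

\section{Preliminaries}

\subsection{An occupancy scheme for pairs of trees}

We call {\it landscape} a random function $B$ on $[0,1]$ of one of two types. A Brownian landscape is a standard Brownian motion. A Poisson landscape is built from a Poisson point measure on $[0,1]\times]0,\infty[$ with Lebesgue intensity, by setting $B_x=y$ if $(x,y)$ is an atom and $B_x=\infty$ if there is no atom above $x$.

The {\it span} of a finite set $X\subset[0,1]$ is the interval $[\min X,\max X]$, and we write $h(X)$ for the infimum of $B$ over the span. A non-empty subset $E\subseteq X$ is called a cluster of $X$ if
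\begin{equation}\label{cluster}
h(\{p,r\})<h(E)\qquad\hbox{for all }p\in E\hbox{ and }r\in X\setminus E\,.
\end{equation}
Clusters consist of consecutive points. When the points of $X$ are uniform and independent of $B$, the clusters are a.s.\ those of the binary tree obtained by cutting $X$ recursively at the gap where $B$ is lowest. Subsets of $X$ then carry the induced trees.

\vskip 2mm
\noindent{\bf Example :} The lowest atom of a Poisson landscape cuts $[0,1]$ at a uniform point, and above the two resulting intervals one finds independent rescaled Poisson landscapes. This is the multiplicative cascade with uniform binary splitting. The number of points to the left of the first cut is uniform on $\{0,\ldots,n\}$, so the tree of $n$ uniform points has the Yule--Harding law. Brownian landscapes will be related to uniform trees in Section 3.
\vskip 2mm

Now take two independent landscapes $B$ and $B'$, each of either type, and an independent Poisson point measure on $[0,1]^2\times]0,\infty[$ with Lebesgue intensity. The projections of its atoms on $[0,1]^2$ are called {\it balls}, and $\Pi_t$ is the set of balls whose last coordinate is at most $t$. A finite set of balls carries two trees: one is defined by the abscissas and $B$, the other by the ordinates and $B'$. We speak of an {\it agreement set} when they coincide. Subsets of agreement sets are agreement sets. A set of balls has a horizontal and a vertical span, and whether it is an agreement set depends only on the landscapes over these spans, up to additive constants.

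A {\it box} is a product $R=I\times J$ of closed subintervals of $[0,1]$, and $|R|$ is its area. We say that a non-empty agreement set $A\subset R$ is {\it sheltered} in $R$ if $I$ contains, on each side of the horizontal span of $A$, a point where $B$ is less than its infimum over that span, and if the same holds for $J$, $B'$ and the vertical span. Let $L_t(R)$ be the largest size of an agreement set in $\Pi_t\cap R$, and $K_t(R)\leq L_t(R)$ the largest size of one that is sheltered in $R$, with value $0$ if there is none. We omit $R$ when it is the unit square, and set
$$f(t):=\E(L_t)\,.$$
Call two boxes {\it unrelated} if their horizontal sides have disjoint interiors, and so do their vertical sides. By scaling and independence of increments,
\begin{equation}\label{scaling}
(L_t(R),K_t(R))\ \hbox{ has the same law as }\ (L_{t|R|},K_{t|R|})\,,
\end{equation}
and these variables are independent when $R$ runs over pairwise unrelated boxes.

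\subsection{Cutting and grafting}

Let $S$ be an agreement set. A {\it piece} of $S$ is a pair $(D,D')$, where $D$ is a cluster and $D'$ is either empty or a cluster strictly contained in $D$. We also use this word for the set $P=D\setminus D'$. Decompositions into regions of this kind are classical, and appear in \cite{Ald22,BS}.

If $D'$ is empty, the {\it horizontal hull} of $P$ is the horizontal span of $D$. Otherwise it is the union of two spans, one of which may be missing: that of the balls of $P$ to the left of $D'$, and that of the balls of $P$ to the right of $D'$. The vertical hull is defined likewise. The hulls of $P$ contain no coordinate of a ball of $S\setminus P$. Two pieces $(D_1,D_1')$ and $(D_2,D'_2)$ are {\it separated} if
$$D_1\cap D_2=\varnothing\,,\quad\hbox{or}\quad D_1\subseteq D_2'\,,\quad\hbox{or}\quad D_2\subseteq D_1'\,.$$
Separated pieces have disjoint horizontal hulls and disjoint vertical hulls.

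\begin{lemma}\label{Lcut}
There is a family ${\cal H}$ of pieces of $S$, arranged as a genealogical tree with root $S$, such that:

\noindent{\rm (i)} A member with $k\geq2$ balls is partitioned into at most $5$ children. Each child has at most $k/2$ balls, and its hulls are contained in those of its parent.

\noindent{\rm (ii)} Two members, neither of which descends from the other, are separated.

\noindent{\rm (iii)} For every real $M\in[1,|S|]$, there are at least $|S|/(2M)$ pairwise separated members with sizes in $[M/20,M]$.
\end{lemma}

\proof Let $(D,D')$ be a piece with $k\geq 2$ balls. If $D'$ is not empty, list the clusters $D=E_0\supset E_1\supset\cdots\supset E_r=D'$ between $D$ and $D'$, and let $i$ be the first index with $|D\setminus E_i|>k/2$. We take for children $(D,E_{i-1})$, $(E_i,D')$ and $(F,\varnothing)$, where $F$ is the cluster $E_{i-1}\setminus E_i$. If $D'$ is empty, we start instead from $(F,\varnothing)$ alone, with $F=D$.

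In either case, if $|F|>k/2$, let $G\subseteq F$ be the smallest cluster with more than $k/2$ balls, and let $G_0,G_1$ be the two clusters into which it splits. We then replace $(F,\varnothing)$ by $(F,G)$, $(G_0,\varnothing)$ and $(G_1,\varnothing)$. Pairs that contain no ball are discarded. This gives (i). The children are pairwise separated, and a piece separated from $(D,D')$ is separated from each child, whence (ii).

Members with sizes in $]2^jM,2^{j+1}M]$ are disjoint by (i), so at most $2|S|/M$ members have size greater than $M$. The maximal members of size at most $M$ therefore form a partition of $S$ into at most $10|S|/M$ pieces. Those of size less than $M/20$ contain at most half of the balls, and (iii) follows. \QED

We say that a box is {\it inscribed} in a piece if its two sides are contained in the corresponding hulls.

\begin{lemma}\label{Lgraft}
Let $P_1,\ldots,P_k$ be pairwise separated pieces of an agreement set $S$. For each $i$, let $A_i$ be an agreement set which is sheltered in a box inscribed in $P_i$. Then replacing each $P_i$ by $A_i$ in $S$ produces an agreement set.
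\end{lemma}

\proof Consider first a single piece $P=D\setminus D'$ and a single set $A$. The following sets form the clusters of a binary tree on $S^*=(S\setminus P)\cup A$:

(a) the clusters of $A$;

(b) the clusters $E$ of $S$ such that $E\cap D=\varnothing$ or $E\subseteq D'$;

(c) the sets $E^*=(E\setminus P)\cup A$, where $E\supseteq D$ is a cluster of $S$.

\noindent It suffices to check that they satisfy \eqref{cluster} in $S^*$ for the abscissas, the argument for the ordinates being the same.

For (a), this holds because $A$ is sheltered and the abscissas of $S\setminus P$ lie outside the hull of $P$. For (b), let $p\in E$ and $a\in A$. One endpoint $r\in P$ of the interval of the hull that contains $a$ lies between $p$ and $a$, so $h(\{p,a\})\leq h(\{p,r\})<h(E)$. For (c), the span of $E^*$ is contained in that of $E$. If $p\in E^*$ and $r\in S\setminus E$, then an endpoint $p'$ of the span of $E$ lies between them, and $h(\{p,r\})\leq h(\{p',r\})<h(E)\leq h(E^*)$.

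This description of the new tree shows that the other pieces are still separated pieces of $S^*$, with unchanged hulls. We may thus iterate. \QED

\subsection{Some uniform estimates for the number of balls}

We shall use the inequality of van den Berg, Kesten and Reimer \cite{BK,Rei}, in the version of \cite{AGH}. Let $E_1,\ldots,E_k$ be measurable events on a finite product of standard probability spaces. The probability that there exist pairwise disjoint sets of coordinates, such that the values of the coordinates in the $i$-th set force $E_i$ to occur, is at most $\prod_i\P(E_i)$.

\begin{lemma}\label{LBK}
Let $R_1,\ldots,R_k$ be boxes, which may overlap, and let $x_1,\ldots,x_k>0$. The probability that there are agreement sets $A_i\subseteq\Pi_t\cap R_i$ with $|A_i|\geq x_i$, whose horizontal spans are pairwise disjoint and whose vertical spans are pairwise disjoint, is at most $\prod_i\P(L_t(R_i)\geq x_i)$.
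\end{lemma}

\proof Divide $[0,1]$ into $N$ equal intervals. We use $3N$ independent coordinates: for each interval, the increments (or the atoms) of $B$ over it, those of $B'$, and the balls of $\Pi_t$ whose abscissa belongs to it. The event $\{L_t(R_i)\geq x_i\}$ is forced by the coordinates of the first and third kinds that meet the horizontal span of $A_i$, together with those of the second kind that meet its vertical span. These sets of coordinates are disjoint when the spans are at mutual distances greater than $2/N$. Apply the inequality above and let $N\to\infty$. \QED

\begin{lemma}\label{Ltail}
The function $f$ is non-decreasing, and $1-\e^{-t}\leq f(t)\leq t$. Further, there is $\varepsilon\in]0,1]$ such that
\begin{align}
&c\lambda^{\varepsilon}f(t)\leq f(\lambda t)\leq\lambda f(t)&&(t>0,\ \lambda\geq1),\label{growth}\\
&\P(L_t\geq xf(t))\leq C\e^{-cx}&&(t\geq1,\ x\geq0),\label{upper}\\
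&\P(K_t\leq x)\leq C\exp\big(-c\sqrt{f(t)/x}\,\big)&&(t>0,\ x\geq1).\label{lower}
\end{align}
\end{lemma}

\proof The first assertions are clear. The upper bound in \eqref{growth} is obtained by keeping each ball of an optimal set in $\Pi_{\lambda t}$ with probability $1/\lambda$.

Let $j,k\geq1$ be integers. By Lemma \ref{Lcut}(iii) with $M=80k$, an agreement set with at least $160jk$ balls has $j$ separated pieces of size at least $4k$. Each of them has $k$ balls in one interval of its horizontal hull and one interval of its vertical hull. Lemma \ref{LBK} therefore gives
$$\P(L_t\geq160jk)\leq\P(L_t\geq k)^j\,.$$
Taking $k=\lceil2f(t)\rceil$ and using Markov's inequality, we get \eqref{upper}. By the Paley--Zygmund inequality, there is then $p_0>0$ such that $\P(L_t\geq f(t)/2)\geq p_0$ for all $t\geq1$.

We next claim that for every integer $j\geq1$ there is $p_j>0$ such that
\begin{equation}\label{seed}
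\P\big(K_{(2j+1)^2t}\geq jf(t)/2\big)\geq p_j\qquad\hbox{for all }t\geq1\,.
\end{equation}
Divide each axis into $2j+1$ equal intervals, and consider the $j$ diagonal squares built on the intervals of even rank. Say that a landscape is tame on an interval if its oscillation there is at most $H$ (Brownian type), or if it has no atom there below $1/H$ (Poisson type). Choose $H$ large, depending only on $j$. Then, independently for each square and with probability at least $p_0/2$, both landscapes are tame on its sides and it contains an agreement set with at least $f(t)/2$ balls.

Suppose that this holds for the $j$ squares. We ask that, in both landscapes, the infima over the $j+1$ odd intervals be less than all values on the even intervals, that the two outer infima be the lowest, and that the inner ones increase from left to right. The conditional probability of this event is bounded below by a positive constant depending only on $j$. In the Poisson case, it suffices to prescribe disjoint ranges in $]0,1/H[$ for the lowest atoms. In the Brownian case, it suffices that on each odd interval the total increment be in $[-1,1]$ and the depth of the minimum below the starting value be in a prescribed unit interval, these unit intervals being far from zero and from each other compared with $j(H+1)$. On this event, each of the $j$ agreement sets is a cluster of their union, and these clusters are arranged in the same way in the two trees. The union is thus a sheltered agreement set, which proves \eqref{seed}.

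Applying \eqref{seed} in $N$ diagonal squares of side $1/N$, we obtain
\begin{equation}\label{trials}
\P\big(K_{N^2(2j+1)^2t}<jf(t)/2\big)\leq(1-p_j)^N\qquad(t\geq1)\,.
\end{equation}
With $j=8$ and $N$ large, this yields some $\lambda_1>1$ such that $f(\lambda_1t)\geq2f(t)$ for all $t\geq1$. The lower bound in \eqref{growth} follows by iteration, since $f(t)$ is of order $t$ on $]0,1]$. With $j=1$, \eqref{trials} and the upper bound in \eqref{growth} show that $\P(K_t<f(t)/(18N^2))\leq(1-p_1)^N$ whenever $t\geq9N^2$. We take $N=\lfloor\sqrt{f(t)/(19x)}\rfloor$ and get \eqref{lower}, which is trivial if $N=0$. \QED

As a consequence, for every integer $q\geq1$ there is $C_q\geq1$ such that, for all $s>0$ and $k\geq100q$,
\begin{equation}\label{poly}
\P(L_s\geq k/100)\leq C_q\left(\frac{f(s)}{k}\right)^q\quad\hbox{and}\quad\P(K_s\leq2k)\leq C_q\left(\frac{k}{f(s)}\right)^q.
\end{equation}
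Only the first bound for $s<1$ is not contained in Lemma \ref{Ltail}. In that case we use $\P(L_s\geq n)\leq s^n/n!$ with $n=\lceil k/100\rceil\geq q$.

\subsection{The boxes that carry an optimal tree}

We now introduce a way of encoding families of boxes. A {\it frame} consists of at most $10$ closed dyadic intervals of some common length $2^{-a}$ on the horizontal axis, and at most $10$ of some common length $2^{-b}$ on the vertical axis. Its boxes are the products of these intervals, and its {\it mass} is their common area $2^{-a-b}$. A frame refines another if each of its intervals is contained in an interval of the other on the same axis.

A {\it record} is a finite rooted ordered tree with at most $5$ children per vertex, in which every vertex $v$ carries a frame that refines the frame of its parent. In addition, at some of the vertices one box of the frame is {\it selected}. Write $m(v)$ for the mass of the frame of $v$ and $\hat v$ for the parent of $v$, with the convention that $m(\hat v)=1$ when $v$ is the root. The {\it cost} of the record is the positive integer
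$$\sum_v(1+d(v))\,,\qquad\hbox{where}\quad d(v):=\log_2\frac{m(\hat v)}{m(v)}\,.$$
There is a numerical constant $\gamma$ such that
\begin{equation}\label{count}
\hbox{there are at most $2^{\gamma w}$ records with cost at most $w$.}
\end{equation}
Indeed, the number of choices for the tree and for the integers $d(v)$ is at most exponential in $w$. Given the frame of $\hat v$ and $d(v)=d$, there are at most $101(d+1)(10\cdot2^d+1)^{20}$ choices for the frame of $v$ and its possible selected box.

The following statement takes the place of the large deviations estimates for the cascade in \cite{Ber}. Its proof is given in the Appendix.

\begin{proposition}\label{Pkey}
There are constants $s_0,\lambda_0,C_0\geq1$ and $c_0\in]0,1]$ with the following property. For all $s\geq s_0$ and $\lambda\geq\lambda_0$, with probability at least $1/2$, there exist an agreement set $S\subseteq\Pi_{\lambda s}$ and a record with $n$ selected boxes such that:

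\noindent{\rm (i)} $n\geq c_0f(\lambda s)/f(s)$, and the cost of the record is at most $C_0n$;

\noindent{\rm (ii)} the selected boxes have area at least $c_0/\lambda$, and are inscribed in $n$ pairwise separated pieces of $S$.
\end{proposition}

\section{Asymptotic regimes}

\subsection{Main results}

We begin with the Poissonized scheme.

\begin{theorem}\label{T1}
There is $\beta\in]0,1]$, which depends only on the types of the two landscapes, such that
$$c\,t^{\beta}\leq f(t)\leq C\,t^{\beta}\qquad\hbox{for all }t\geq1\,.$$
\end{theorem}

\proof The main step is to show that
\begin{equation}\label{ratio}
\frac{f(\lambda s')}{f(s')}\geq c\,\frac{f(\lambda s)}{f(s)}\qquad\hbox{for all }\lambda,s,s'\geq1\,.
\end{equation}
By \eqref{growth}, multiplying the arguments of $f$ by bounded factors only affects the constant. So we may assume that $s\geq s_0$, $\lambda\geq\lambda_0$ and $\eta f(s')\geq1$, where $\eta>0$ is a small constant to be chosen.

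Call a box $R$ {\it poor} if $K_{\lambda s'}(R)\leq\eta f(s')$. When $|R|\geq c_0/\lambda$, we have $f(\lambda s'|R|)\geq c_0f(s')$. By \eqref{scaling} and \eqref{lower}, such a box is poor with probability at most $p(\eta)=C\exp(-c/\sqrt\eta)$.

Consider the event that, for some $n\geq1$, there is a record of cost at most $C_0n$ whose $n$ selected boxes are pairwise unrelated, have area at least $c_0/\lambda$, and include at least $n/2$ poor ones. By \eqref{count} and independence, its probability is at most
$$\sum_{n\geq1}2^{\gamma C_0n}\,2^n\,p(\eta)^{n/2}\,.$$
We fix $\eta$ so that this sum is at most $1/4$.

Thus, with probability at least $1/4$, the set $S$ and the record of Proposition \ref{Pkey} exist, and at least $n/2$ of the selected boxes are not poor. Each of the latter contains a sheltered agreement set of more than $\eta f(s')$ balls of $\Pi_{\lambda s'}$. By Lemma \ref{Lgraft}, the union of these sets is contained in an agreement set, and hence is one. We get
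$$L_{\lambda s'}\geq\frac{c_0\eta}{2}\,\frac{f(\lambda s)}{f(s)}\,f(s')$$
with probability at least $1/4$, and \eqref{ratio} follows.

Taking $s=1$, and then $s'=1$, we find constants $c_1,C_1$ such that
$$c_1f(\lambda)f(s)\leq f(\lambda s)\leq C_1f(\lambda)f(s)\qquad(\lambda,s\geq1)\,.$$
Iterate these inequalities along the powers of a fixed $t>1$. Since $f$ is monotone,
$$\frac{\ln(c_1f(t))}{\ln t}\leq\liminf_{u\to\infty}\frac{\ln f(u)}{\ln u}\leq\limsup_{u\to\infty}\frac{\ln f(u)}{\ln u}\leq\frac{\ln(C_1f(t))}{\ln t}\,.$$
Letting $t\to\infty$, we see that the two limits have a common value $\beta$, which lies in $[\varepsilon,1]$ by \eqref{growth}. The same display now reads $c_1f(t)\leq t^{\beta}\leq C_1f(t)$. \QED

We can now return to trees with a fixed number of leaves.

\begin{theorem}\label{T2}
Consider two independent rooted binary trees on $\{1,\ldots,n\}$, each of which is either uniform or Yule--Harding. Let $\beta$ be the exponent of Theorem \ref{T1}, where a Brownian landscape is taken for a uniform tree and a Poisson landscape for a Yule--Harding tree. Then
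$$\sup_{n\geq1}\P(M_n\geq xn^{\beta})\leq C\e^{-cx}\qquad\hbox{and}\qquad\lim_{x\to\infty}\ \sup_{n\geq1}\P(M_n\leq n^{\beta}/x)=0\,.$$
In particular, for every $q>0$, the sequence $n^{-q\beta}\E(M_n^q)$ is bounded away from $0$ and $\infty$.
\end{theorem}

\proof Replace every Brownian landscape by a normalized Brownian excursion, leave the Poisson landscapes as they are, and write $L_t^{\rm ex}$ for the resulting version of $L_t$. The tree that a normalized excursion defines on $n$ independent uniform points is uniform \cite{Ald93}. So $M_n$ can be realized as the largest size of an agreement set among the first $n$ balls. This quantity is non-decreasing in $n$, and the sequence is independent of the number of balls in $\Pi_t$. Hence for every $k$,
\begin{equation}\label{depoisson}
\P(M_n\geq k)\leq2\,\P(L^{\rm ex}_{2n}\geq k)\qquad\hbox{and}\qquad\P(M_n\leq k)\leq2\,\P(L^{\rm ex}_{n/2}\leq k)\,.
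\end{equation}

We use two standard facts about Brownian excursions; see \cite[Chapter XII]{RY}. First, with positive probability, Brownian motion completes before time $1$ a positive excursion of duration greater than $1/2$. Given its endpoints, this excursion is a rescaled normalized excursion. Looking at the balls over such excursions, we get
$$\P(L^{\rm ex}_{t/4}\geq k)\leq C\,\P(L_t\geq k)\,.$$
The first claim follows from \eqref{depoisson}, \eqref{upper} and Theorem \ref{T1}.

Second, the law of the increments of a normalized excursion on $[1/3,2/3]$ is absolutely continuous with respect to Wiener measure. Let $R=[1/3,2/3]^2$. As $M_n\geq1$, we may suppose that $n^{\beta}/x\geq1$. Then \eqref{scaling}, \eqref{lower} and Theorem \ref{T1} give
$$\P(L_{n/2}(R)\leq n^{\beta}/x)\leq C\e^{-c\sqrt x}\,.$$
By absolute continuity, the same probability for $L^{\rm ex}_{n/2}(R)$ also tends to $0$ as $x\to\infty$, uniformly in these $n$. We conclude from $L^{\rm ex}_{n/2}\geq L^{\rm ex}_{n/2}(R)$ and \eqref{depoisson}. \QED

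Let $\tilde M_n$ be the analog of $M_n$ for two independent uniform unrooted binary trees, which is the setting of \cite{Ald22,Khe,BS}.

\begin{corollary}\label{C1}
Let $\beta$ be the exponent for two uniform rooted trees. Then $\tilde M_n/n^{\beta}$ is bounded in $L^q(\P)$ for every $q\geq1$, and $n^{\beta}/\tilde M_n$ is tight.
\end{corollary}

\proof Forgetting the root of a uniform rooted tree gives a uniform unrooted tree. So we may arrange that $\tilde M_n\geq M_n$, which proves the second claim.

For the first, we may assume that $q\beta\geq2$. Fix $k\geq3$ and realize the two trees as restrictions of independent uniform unrooted trees $T$ and $T'$, which have $k$ additional leaves $r_1,\ldots,r_k$ and $r'_1,\ldots,r'_k$ respectively. Using $r_i$ and $r_j'$ as roots, we obtain a variable $M^{i,j}$ with the law of $M_n$.

The subtree of $T$ spanned by the additional leaves has $2k-3$ edges. Let $X_e$ be the set of labels in $\{1,\ldots,n\}$ that branch off the edge $e$, and define $X'_{e'}$ similarly for $T'$. Recall that a uniform tree can be grown by attaching leaves one at a time to uniformly chosen edges. Two given labels therefore branch off the same edge with probability $3/(2k-1)$, so
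\begin{equation}\label{remy}
\sum_e\E\big(|X_e|^2\big)\leq n^2\left(\frac1n+\frac3{2k-1}\right).
\end{equation}
Moreover, given $X_e$, the trees induced on $X_e$ by $T$ and $T'$ are independent and uniform. We write $\tilde M(X_e)$ for the size of their maximum agreement subtree.

Let $n\geq 2$ and let $S$ be an optimal set for $\tilde M_n$. Some edge of the common subtree splits $S$ into parts $S_1$ and $S_2$, both of size at least $|S|/3$. Pick an edge of $T$ and an edge of $T'$ that induce this split. If the side of $S_2$ contains some $r_i$ in $T$ and some $r'_j$ in $T'$, then the trees rooted at $r_i$ and $r_j'$ agree on $S_1$. Otherwise $S_2$ is contained in some $X_e$ or some $X'_{e'}$. Thus
$$(\tilde M_n/3)^q\leq\sum_{i,j}(M^{i,j})^q+\sum_e\tilde M(X_e)^q+\sum_{e'}\tilde M(X'_{e'})^q\,.$$
Set $u_n=\max_{1\leq m\leq n}m^{-q\beta}\E(\tilde M_m^q)$. By Theorem \ref{T2}, \eqref{remy} and $q\beta\geq2$,
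$$n^{-q\beta}\E(\tilde M_n^q)\leq3^q\left(Ck^2+2u_n\Big(\frac1n+\frac3{2k-1}\Big)\right).$$
For $k$ large and $n\geq k$, the coefficient of $u_n$ is at most $1/2$. Hence $(u_n)$ is bounded. \QED

\noindent{\bf Remark :} The results of Khezeli \cite{Khe} and of Budzinski and S\'enizergues \cite{BS} now say that $0.4464\leq\beta<1/2$ for uniform trees. Neither was used above.

\subsection{Interpretation in terms of multiplicative cascades}

When both landscapes are of Poisson type, $\beta$ can be compared with critical parameters of cascades of boxes. The lower bound below uses recursive matching, as in \cite{Ald22,Khe}. The upper bound exploits the loss in the Cauchy--Schwarz inequality when two cuts are not in the same proportions, an idea taken from \cite{BS}.

\begin{proposition}\label{PYule}
For two Yule--Harding trees, $0.467<\beta\leq81/164<0.494$.
\end{proposition}

\proof The lowest atoms of the two landscapes cut the axes at independent uniform points $U$ and $U'$. We write $\bar U=1-U$ and $\bar U'=1-U'$. The two cuts define four quadrants and four strips. Given $U$ and $U'$, the identity in law \eqref{scaling} for $L_t(R)$ holds when $R$ is any of these boxes. An agreement set lies either in a strip or in two opposite quadrants. Conversely, the union of two agreement sets in opposite quadrants is an agreement set. This is the recursion of \cite{SW}.

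Keep the quadrant formed by the two longer intervals and the opposite one, and repeat this operation inside each of them. After $k$ generations we have $2^k$ boxes, and $f(t)\geq\E\big(\sum_Rf(t|R|)\big)$. Their areas form a multiplicative cascade, with $\E\big(\sum_R|R|^{\theta}\big)=\Lambda(\theta)^k$ and
$$\Lambda(\theta)=\big(\E\max(U,\bar U)^{\theta}\big)^2+\big(\E\min(U,\bar U)^{\theta}\big)^2=\frac{(2-2^{-\theta})^2+4^{-\theta}}{(1+\theta)^2}\,.$$
Divide by $t^{\beta}$ and let $t\to\infty$. Theorem \ref{T1} and Fatou's lemma show that $\Lambda(\beta)^k$ is bounded in $k$, so $\Lambda(\beta)\leq1$. The function $\Lambda$ decreases, and at $\theta=0.467$ the numerator exceeds $2.1529$ while the denominator is less than $2.1521$. This proves the lower bound.

For the upper bound, take $q=82$ and $\theta=81/164$, and set $g(t)=\E(L_t^q)^{1/q}$. We bound the $q$-th power of the maximum of the six possibilities by the sum of their $q$-th powers, and use Minkowski's inequality conditionally on $U$ and $U'$. This gives
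$$g(t)^q\leq2\,\E\Big(\big(g(tUU')+g(t\bar U\bar U')\big)^q\Big)+4\,\E\big(g(tU)^q\big)\,.$$
Let $a_t=\sup_{s\leq t}s^{-\theta}(g(s)-1)^+$, which is finite because $g$ is non-decreasing and $g(0+)=0$. Inserting $g(s)\leq1+a_ts^{\theta}$ and using Minkowski's inequality again, we get $g(t)\leq\Gamma^{1/q}a_tt^{\theta}+C$, where
$$\Gamma=2\,\E\Big(\big((UU')^{\theta}+(\bar U\bar U')^{\theta}\big)^q\Big)+\frac4{1+\theta q}\,.$$
Hence $a_t\leq\max(a_1,\Gamma^{1/q}a_t+C)$. If $\Gamma<1$, then $a_t$ is bounded, so that $f(t)\leq g(t)=O(t^{\theta})$ and $\beta\leq\theta$.

To estimate $\Gamma$, write $U=\sin^2\phi$ and $U'=\sin^2\phi'$, where $\phi$ and $\phi'$ have density $\sin2x$ on $[0,\pi/2]$. By concavity,
$$(UU')^{\theta}+(\bar U\bar U')^{\theta}\leq2^{1-2\theta}\left(\sqrt{UU'}+\sqrt{\bar U\bar U'}\right)^{2\theta}=2^{1-2\theta}\cos^{2\theta}(\phi-\phi')\,.$$
The density of $\phi-\phi'$ is at most $\int_0^{\pi/2}\sin^22x\,{\rm d}x=\pi/4$, and $\cos x\leq\e^{-x^2/2}$ for $|x|\leq\pi/2$. Since $2\theta q=81$ and $(1-2\theta)q=1$,
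$$\Gamma\leq\pi\sqrt{\frac{2\pi}{81}}+\frac8{83}<0.98\,,$$
which completes the proof. \QED

\vskip 4mm
\noindent{\large\bf Appendix : Proof of Proposition \ref{Pkey}}
\vskip 2mm

Recall the constants $\varepsilon$ and $\gamma$ from \eqref{growth} and \eqref{count}. Fix an integer $q\geq48(\gamma+1)/\varepsilon$, and then an integer $j_0$ with $2^{j_0}\geq100q$. By \eqref{upper} and \eqref{lower}, there is $\kappa\geq1$ such that
\begin{equation}\label{typical}
f(t)/\kappa\leq L_t\leq\kappa f(t)
\end{equation}
holds with probability at least $3/4$ whenever $f(t)\geq\kappa$. Choose $s_0\geq1$ with $f(s_0)\geq20\cdot2^{j_0}$, and choose $\lambda_0$ so that $f(\lambda s)\geq\kappa f(s)$ for all $\lambda\geq\lambda_0$ and $s>0$. We take $s\geq s_0$ and $\lambda\geq\lambda_0$, and set
$$t=\lambda s\,,\qquad j_*=\log_2f(t)\,,\qquad N_j=2^{-j}f(t)\,.$$
The constants $c$ and $C$ below may depend on $q$ and $\kappa$, but not on $s$, $\lambda$ or $j$.

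\vskip 2mm
\noindent{\bf A bound valid for all records.}\hskip10pt For an integer $j\geq j_0$ and a box $R$, put
$$\delta_j(R)=\big|\log_2f(t|R|)-j\big|\,.$$
Say that a record is {\it $j$-overfull} if its selected boxes all satisfy $f(t|R|)\leq2^j$, and contain agreement sets of at least $2^j/100$ balls of $\Pi_t$ whose spans are pairwise disjoint on each axis. Say that it is {\it $j$-underfull} if its selected boxes are pairwise unrelated, and all satisfy $f(t|R|)>2^j$ and $K_t(R)\leq2^{j+1}$.

A given record with selected boxes $R_1,\ldots,R_n$ has either property with probability at most
$$C_q^{\,n}\,2^{-q\sum_i\delta_j(R_i)}\,.$$
This follows from \eqref{scaling} and \eqref{poly}, together with Lemma \ref{LBK} in the first case and independence in the second.

Let ${\cal E}$ be the event that, for every $j\geq j_0$, every $j$-overfull or $j$-underfull record satisfies
\begin{equation}\label{allrecords}
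q\sum_{i=1}^n\delta_j(R_i)\leq(\gamma+1)w+n\log_2C_q+|j-j_*|+5\,,
\end{equation}
where $w$ is its cost. By \eqref{count}, the complement of ${\cal E}$ has probability at most
$$2\sum_j\sum_{w\geq1}2^{\gamma w}\,2^{-(\gamma+1)w-|j-j_*|-5}\leq3/16\,.$$
So ${\cal E}$ and \eqref{typical} hold together with probability at least $1/2$. We work on this event from now on, and the rest of the argument is deterministic.

\vskip 2mm
\noindent{\bf The records of an optimal set.}\hskip10pt Let $S\subseteq\Pi_t$ be an agreement set of size $L_t$, and let ${\cal H}$ be the family given by Lemma \ref{Lcut}. The {\it class} of $P\in{\cal H}$ is $j(P)=\lfloor\log_2|P|\rfloor$. We consider only members of class at least $j_0$. The class decreases strictly from parent to child, so the members of class $j$ are pairwise separated. Their number $n_j$ is at most $\kappa N_j$.

We attach a frame to each $P$. Let $2^{-a}$ be the greatest length of a closed dyadic interval contained in its horizontal hull. Each of the one or two intervals of this hull has length less than $4\cdot2^{-a}$ and non-dyadic endpoints. It therefore meets at most $5$ dyadic intervals of length $2^{-a}$, and we put these in the frame. We do the same on the vertical axis, and write $m(P)$ for the mass of the frame. Since hulls are nested, the frame of a child refines that of its parent. The frame of $P$ has two useful boxes:

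$\bullet$ One of its boxes, $R^-(P)$, is inscribed in $P$. Lemma \ref{Lgraft} and the maximality of $S$ imply that $K_t(R^-(P))\leq|P|$.

$\bullet$ Sort the balls of $P$ according to the interval of the hull and the interval of the frame to which they belong, on each axis. There are at most $100$ possibilities. So some box $R^+(P)$ of the frame contains a subset of $P$ with at least $|P|/100$ balls, whose spans lie within the hulls of $P$.

Define
$$\delta(P)=\big|\log_2f(t\,m(P))-j(P)\big|\qquad\hbox{and}\qquad\Delta_j=\sum_{P:\,j(P)=j}\delta(P)\,.$$
Let $j_0\leq j\leq j(S)$. Then $N_j\geq1/\kappa$, and consequently $|j-j_*|+5\leq CN_j$. The members of class at least $j$, with their frames, form a record. We denote its cost by $w_j$; it does not depend on which boxes are selected.

If we select $R^+(P)$ for the members of class $j$ such that $f(t\,m(P))\leq2^j$, this record is $j$-overfull. If instead we select $R^-(P)$ for the other members of class $j$, it is $j$-underfull. Adding the two instances of \eqref{allrecords}, we obtain
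\begin{equation}\label{first}
\Delta_j\leq\frac{2(\gamma+1)}{q}\,w_j+CN_j\,.
\end{equation}

In the other direction, the cost is controlled by the deviations. If $P$ has parent $\hat P$, then by \eqref{growth},
$$\varepsilon\,d(P)\leq\log_2\frac{f(t\,m(\hat P))}{f(t\,m(P))}+C\leq j(\hat P)-j(P)+\delta(\hat P)+\delta(P)+C\,.$$
For the root, \eqref{growth} and \eqref{typical} give $\varepsilon\,d(S)\leq\delta(S)+C$. We sum over the members of class at least $j$. Each has at most $5$ children, and $\sum_{i\geq j}(1+i-j)n_i\leq4\kappa N_j$. Therefore
\begin{equation}\label{second}
w_j\leq\frac6\varepsilon\sum_{i\geq j}\Delta_i+CN_j\,.
\end{equation}

By our choice of $q$, \eqref{first} and \eqref{second} imply that $\Delta_j\leq\frac14\sum_{i\geq j}\Delta_i+CN_j$. Let $\Theta$ be the maximum of $\Delta_j/N_j$ over $j_0\leq j\leq j(S)$. As $\sum_{i\geq j}N_i=2N_j$, we find $\Theta\leq\Theta/2+C$, so $\Theta\leq2C$. Returning to \eqref{second}, we conclude that
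\begin{equation}\label{conclusion}
w_j+\sum_{i\geq j}\Delta_i\leq CN_j\qquad\hbox{for all }j_0\leq j\leq j(S)\,.
\end{equation}

\vskip 2mm
\noindent{\bf End of the proof.}\hskip10pt Take $M=f(s)$ and $j=\lfloor\log_2(M/20)\rfloor$. Our choices of $s_0$ and $\lambda_0$ ensure that $M\leq|S|$ and $j_0\leq j\leq j(S)$. Note also that $N_j\leq40f(t)/f(s)$.

By Lemma \ref{Lcut}(iii), there are at least $f(t)/(2\kappa f(s))$ pairwise separated members of ${\cal H}$ of class at least $j$. By \eqref{conclusion}, at least half of them satisfy $\delta(P)\leq C$. For each such piece,
$$f(t\,m(P))\geq2^{j-C}\geq c\,f(s)\,.$$
The lower bound in \eqref{growth} then yields $t\,m(P)\geq cs$, that is $m(P)\geq c/\lambda$.

In the record formed by the members of class at least $j$, we select the boxes $R^-(P)$ of these pieces. Their number $n$ is at least $f(t)/(4\kappa f(s))$, and the cost of the record is $w_j\leq CN_j\leq Cn$. Both assertions of Proposition \ref{Pkey} are thus established. \QED

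\end{document}
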